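\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{Step1}{Step 1}
\newtheorem*{Step2}{Step 2}
\newtheorem*{Step3}{Step 3}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{defn}{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{mainresult}{Main Result}
\newtheorem*{remarks}{Remarks}

\def\M{\overline{M}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title{Divisors on $\M_g$ without Zariski decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 4$, we exhibit a nonempty open cone of big divisor classes on $\M_g$ whose rational members have no Zariski decomposition, even with real coefficients, on any birational model or generically finite cover. The simplest divisor with this property is $a\lambda-\delta_2$ for $a\gg0$. For $g\neq5$, there are examples $a\lambda-\sum b_i\delta_i$ with every $b_i$ positive. The obstruction is found near a single fiber of the Torelli map.
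\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Why genus four?}
The asymptotic study of linear series on a surface rests on the following result.

\begin{thm}[Zariski \cite{Za}]
Every effective divisor $D$ on a smooth projective surface is a sum $P+N$ of a nef and an effective $\Q$-divisor, with $H^0(\lfloor mP\rfloor)=H^0(mD)$ for all $m\geq1$.
\end{thm}

In higher dimensions one must first blow up base loci. One must also allow real coefficients, as Cutkosky showed \cite{Cu}. We use the definition of Cutkosky, Kawamata and Moriwaki, and we permit covers as well as blow-ups.

\begin{defn}[Zariski decomposition]
Let $D$ be a big $\Q$-Cartier divisor on a normal projective variety $V$. An \emph{alteration} of $V$ is a generically finite surjective morphism $\phi:Y\to V$ from a smooth projective variety. A \emph{Zariski decomposition of $D$ on $Y$} is an equality of $\R$-divisors $\phi^*D=P+N$ such that
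\begin{itemize}
\item[(1)] $P$ is nef and $N$ is effective,
\item[(2)] $H^0(Y,\lfloor mP\rfloor)=H^0(Y,\lfloor m\phi^*D\rfloor)$ for all $m\geq1$.
\end{itemize}
\end{defn}

Nakayama constructed a big divisor, on a projective bundle over an abelian surface, which has no Zariski decomposition on any birational model \cite[Ch.~IV]{Nak}. One might expect better of the moduli space of stable curves. Cacciola, Lopez and Viviani showed that in large genus the canonical divisor has no decomposition on $\M_g$ itself \cite{CLV}, but finite generation \cite{BCHM} provides one on a blow-up. This raises the following question.

\begin{problem}
Does every big divisor on $\M_g$ have a Zariski decomposition on some birational model, or at least on some alteration?
\end{problem}

Several pathologies are known for spaces of \emph{pointed} curves. Keel found nef divisors which are not semiample \cite{Ke}. Chen and Coskun \cite{CC} and Mullane \cite{Mu} found effective cones which are not polyhedral. Castravet and Tevelev proved that the Cox ring of $\M_{0,n}$ is not finitely generated for large $n$ \cite{CT}, and Braun has recently reached $n=7$ \cite{Br}. Statements of this kind would not answer the problem even on $\M_g$, since all three phenomena occur on surfaces, where Zariski's theorem holds.

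What does obstruct a decomposition is the behavior of the asymptotic orders of vanishing of $D$, in the sense of \cite{ELMNP}. If $D$ has a decomposition, these vary piecewise linearly on every cone of monomial valuations. Nakayama's example violates this because the nef cone of an abelian surface can be round. A related failure of piecewise linearity is used in \cite{BBHJ} to study Siegel--Jacobi forms.

We find the required curvature in the fibers of the Torelli map. Attach fixed tails to a fixed curve $C_0$, and let the points of attachment move on $C_0$. The Jacobian stays constant, and the leading term of a modular form along this family is an effective divisor on a power of $C_0$. If $C_0$ is elliptic and carries three tails, we meet the round cone of $C_0^3/C_0\simeq C_0\times C_0$, the surface which also underlies \cite{CC}. If $C_0$ has genus at least two and carries two tails, we meet the curvature of the effective cone of $C_0\times C_0$ near a fiber class, which goes back to Vojta \cite{Vo} and Rabindranath \cite{Ra}. Both configurations first occur in genus four. By showing that global sections on $\M_g$ detect this curvature, we obtain our main result.

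\begin{mainresult}
Let $g\geq4$, and let $b_0,\ldots,b_{\lfloor g/2\rfloor}$ be rational numbers. Set $b_{g-i}=b_i$, and assume one of the following:
\begin{itemize}
\item[(I)] $b_1\geq0$, $b_3\geq 0$, and $b_2>b_3+\max\{b_1,b_3\}$,
\item[(II)] $b_1\leq0<b_2$.
\end{itemize}
Then for every sufficiently large $a\in\Q$, the divisor $a\lambda-\sum b_i\delta_i$ is big and has no Zariski decomposition on any alteration of $\M_g$. The same holds for all rational classes in some nonempty open cone of $N^1(\M_g)_\R$.
\end{mainresult}

\begin{remarks}
\begin{itemize}
\item[]
\item[(1)] For $g\neq5$, condition (I) can be satisfied with every $b_i>0$. In genus four it reads $b_2>2b_1\geq0$. In genus five it is empty, and only (II) applies.
\item[(2)] In particular, the section rings of these divisors are not finitely generated. Since we allow alterations, the pullbacks of these divisors to the moduli spaces of spin curves, Prym curves, or curves with level structure have no birational Zariski decomposition either.
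\item[(3)] We obtain no explicit bound for $a$. Our method says nothing about $g=3$, or about the divisors $a\lambda-\delta$.
\end{itemize}
\end{remarks}

\subsection{Outline of results}
In Section \ref{S:local}, we study a neighborhood of the Torelli fiber over a product of Jacobians. Section \ref{S:model} describes the branches of the boundary there. In Section \ref{S:nef}, we show that a combination of these branches is nef on the whole fiber as soon as certain quadratic forms are semidefinite. In Section \ref{S:functions}, we construct local functions with prescribed leading terms.

In Section \ref{S:global}, we pass to sections on $\M_g$. Section \ref{S:statement} reduces the main result to a lower and an upper bound on orders of vanishing, which are proved in Sections \ref{S:lower} and \ref{S:upper}. The upper bound is the more delicate. It uses infinitely many local functions, each of which becomes global only after twisting by an uncontrolled multiple of $\lambda$. We return to a fixed value of $a$ by interpolating with one explicit product of periods.

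In Appendix \ref{A:PL}, we prove that a Zariski decomposition on an alteration forces piecewise linearity.

\subsection{Notation}
We work over $\C$. We regard $\lambda$, $\delta_i=\delta_{g-i}$ and $\delta=\delta_0+\cdots+\delta_{\lfloor g/2\rfloor}$ as $\Q$-Cartier divisors on the coarse space $\M_g$, normalized so that they pull back to the usual classes on the stack. The divisor $12\lambda-\delta$ is ample \cite{CH}. We write $\pi:\M_g\to A_g^*$ for the Torelli morphism to the Satake compactification \cite{Nam}. The class $\lambda$ is big and is the pullback of an ample $\Q$-divisor on $A_g^*$, and $\pi^{-1}(A_g)$ is the locus of curves of compact type.

For a smooth curve $C$, we denote by $\Delta_{ij}\subset C^d$ the diagonals and by $K_i$ the pullback of $K_C$ from the $i^{th}$ factor. The Fulton--MacPherson space $C[d]\to C^d$ parametrizes stable $d$-pointed curves consisting of $C$ and rational tails. It has boundary divisors $\delta_I$, for $|I|\geq2$, and cotangent classes $\psi_i$. On $C[d]$, we have
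\begin{equation}\label{E:psi}
\psi_i=K_i+\sum_{I\ni i}\delta_I,\qquad \Delta_{ij}=\sum_{I\ni i,j}\delta_I .
\end{equation}

\section{Geometry of the Torelli fiber}\label{S:local}
Throughout this section, we fix pairwise non-isomorphic smooth curves $C_0,\ldots,C_r$ of genera $g_0,\ldots,g_r$. In the two cases of the main result, we take
\begin{align*}
&\text{(I)}& r&=3,&(g_0,g_1,g_2,g_3)&=(1,1,1,g-3),\\
&\text{(II)}& r&=2,&(g_0,g_1,g_2)&=(g-2,1,1).
\end{align*}
Let $A=\prod J(C_k)$ with the product polarization, and let $G$ be its automorphism group. A principally polarized abelian variety decomposes uniquely into indecomposable factors, so $G$ preserves each $J(C_k)$.

A \emph{cut} is a nonempty proper subset $S\subset\{0,\ldots,r\}$, identified with its complement. We write $g_S=\sum_{k\in S}g_k$, which is defined up to $g_S\leftrightarrow g-g_S$.

\subsection{The boundary near a product}\label{S:model}
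Give $A$ a level $3$ structure, and let $U$ be a small $G$-invariant ball around the resulting point of $A_g[3]$. We identify $U$ with a neighborhood of a block diagonal matrix in the Siegel space, and we shrink $U$ whenever convenient. Let
$$\rho:X\to U$$
be the preimage of $U$ in the moduli space of curves of compact type with level $3$ structure. Then $X$ is a complex manifold, \'etale over the stack of stable curves. The map $\rho$ is proper, and $X/G=\pi^{-1}(U/G)$ is an analytic open subset of $\M_g$. Let $F\subset X$ be the fiber over $A$, and fix a trivialization of $\lambda$ on $U$.

For a cut $S$, let $B_S\subset X$ be the locus of curves with a node which splits the first homology as
$$\bigoplus_{k\in S}H_1(C_k)\ \oplus\ \bigoplus_{k\notin S}H_1(C_k).$$
We abbreviate $B_{\{i\}}$ to $B_i$.

\begin{lemma}\label{L:model}
For $U$ sufficiently small, we have:
\begin{itemize}
\item[(1)] The boundary of $X$ is the normal crossing divisor $\sum_S B_S$. Each $B_S$ is smooth and $G$-invariant.
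\item[(2)] The divisor $\sum b_i\delta_i$ pulls back to $\sum_S b(S)B_S$, where $b(S):=b_{g_S}$.
\item[(3)] The divisor $-\sum_S B_S$ is ample on $F$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\rho$ is proper, we may assume that every component of the boundary meets $F$. By Torelli's theorem, the components of positive genus of a curve in $F$ are $C_0,\ldots,C_r$, so each node determines a cut. Two nodes with the same cut would bound a subcurve of genus zero meeting the rest of the curve in two points, contrary to stability. This proves (1), and (2) follows. For (3), restrict $12\lambda-\delta$ along the finite map $F\to\M_g$.
\end{proof}

\subsection{Nef classes on the fiber}\label{S:nef}
The fiber $F$ has many components. The following parametrization of boundary divisors lets us treat them all at once.

\begin{definition}[Admissible weighting]\label{D:weighting}
A \emph{weighting} $w$ is a collection of rational numbers $w_{kl}=w_{lk}$, indexed by pairs $k\neq l$ in $\{0,\ldots,r\}$. For each cut $S$, we set
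$$n_S(w)=\sum_{k\in S,\ l\notin S}w_{kl}.$$
We say that $w$ is \emph{admissible} if, for each $j=0,\ldots,r$, the real quadratic form
$$Q_j(u)=\frac{g_j-1}{g_j}\sum_{l\neq j}w_{jl}\,u_l^2+\sum_{\substack{k<l\\ k,l\neq j}}w_{kl}\,(u_k-u_l)^2$$
is positive semidefinite.
\end{definition}

Note that an admissible weighting may have negative entries.

\begin{proposition}\label{P:nef}
If $w$ is admissible, then $-\sum_S n_S(w)B_S$ is nef on $F$.
\end{proposition}
\begin{proof}
Let $T$ be a tree with vertices $0,\ldots,r$, and let $d_j$ be the valence of $j$. Gluing along $T$, and identifying the Jacobian with $A$, gives a map
$$\prod_j C_j[d_j]\longrightarrow F.$$
Finitely many such maps cover $F$. Indeed, given a curve in $F$, we may assign each maximal connected subcurve of genus zero to one of the $C_j$ which it meets. It therefore suffices to check nefness after pulling back by one of these maps.

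For $l\neq j$, let $x_l$ be the marked point of the $j^{th}$ factor corresponding to the edge of $T$ which leads from $j$ towards $l$. Let $R_{kl}$ be the sum of the $B_S$ over the cuts separating $k$ from $l$, so that
$$\sum_S n_S(w)B_S=\sum_{k<l}w_{kl}R_{kl}.$$
We compute the pullback of $-R_{kl}$ by the usual formula for gluing maps \cite[Ch.~XVII]{ACG}. Each edge on the path from $k$ to $l$ contributes its two cotangent classes. Each boundary divisor whose node separates $C_k$ from $C_l$ contributes with coefficient $-1$. By \eqref{E:psi}, the contribution of the $j^{th}$ factor is as follows.
\begin{itemize}
\item[(a)] If $j=k$, it is $\psi_{x_l}-\sum_{I\ni x_l}\delta_I=K_{x_l}$. The case $j=l$ is symmetric.
\item[(b)] If $j\neq k,l$ and the markings $x_k,x_l$ are different, it is
$$\psi_{x_k}+\psi_{x_l}-\sum_{|I\cap\{x_k,x_l\}|=1}\delta_I=K_{x_k}+K_{x_l}+2\Delta_{x_kx_l}.$$
\item[(c)] If $j\neq k,l$ and $x_k=x_l$, it is zero.
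\end{itemize}

Now let $Z$ be a smooth complete curve mapping to $C_j[d_j]$, and regard each $x_l$ as a morphism $Z\to C_j\subset J(C_j)$. If $\theta$ is the principal polarization, then $\|y\|^2:=2\deg y^*\theta$ is a positive semidefinite quadratic form on the group of morphisms $y:Z\to J(C_j)$. Since $\theta\cdot C_j=g_j$, the class in (a) has degree $\frac{g_j-1}{g_j}\|x_l\|^2$ on $Z$. The pullback of $2\theta$ by the difference map $C_j\times C_j\to J(C_j)$ is numerically $K_1+K_2+2\Delta_{12}$, so the classes in (b) and (c) have degree $\|x_k-x_l\|^2$. The total degree is therefore
$$\frac{g_j-1}{g_j}\sum_{l\neq j}w_{jl}\|x_l\|^2+\sum_{\substack{k<l\\ k,l\neq j}}w_{kl}\|x_k-x_l\|^2 .$$
Diagonalizing $\|\cdot\|^2$ on the real span of the $x_l$ expresses this number as a sum of values of $Q_j$. Hence it is nonnegative.
\end{proof}

\subsection{Functions with prescribed leading term}\label{S:functions}
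Fix a point $x\in F$ whose curve is obtained by attaching $C_1,\ldots,C_r$ to $C_0$ at distinct points. The branches through any point of the orbit $Gx$ are exactly $B_1,\ldots,B_r$. We write $t_1,\ldots,t_r$ for their local equations.

\begin{definition}\label{D:realizable}
A collection of rational numbers $(n_S)$ is \emph{realizable} if, after shrinking $U$, there exist an integer $m>0$ clearing denominators and a meromorphic function $f$ on $X$ such that
\begin{itemize}
\item[(1)] $\divi f\geq m\sum_S n_SB_S$,
\item[(2)] near each point of $Gx$, the holomorphic function $f/\prod_{i=1}^r t_i^{mn_i}$ does not vanish identically on $\{t_1=\cdots=t_r=0\}$.
\end{itemize}
Here $n_i$ stands for $n_{\{i\}}$.
\end{definition}

\begin{proposition}\label{P:realizable}
Let $w$ be a weighting.
\begin{itemize}
\item[(1)] If $w$ is admissible, then $(n_S(w)+\eta)$ is realizable for every rational $\eta>0$.
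\item[(2)] If $w_{01},\ldots,w_{0r}$ and $w_{12}$ are nonnegative and all other entries vanish, then $(n_S(w))$ itself is realizable.
\end{itemize}
\end{proposition}
\begin{proof}
For (1), the divisor $-\sum(n_S(w)+\eta)B_S$ is ample on $F$ by Proposition \ref{P:nef} and Lemma \ref{L:model}(3). Since $\rho$ is proper, it is relatively ample after shrinking $U$. A multiple then has a section which is nonzero at every point of $Gx$, and this section is the required function.

For (2), choose one normalized differential $\omega_k$ from the block of each $C_k$. Let $\tau_{kl}$ be the corresponding entries of the period matrix. These are holomorphic functions on $X$, and $\tau_{kl}$ vanishes on $B_S$ whenever $S$ separates $k$ from $l$. Thus
$$f=\prod_{k<l}\tau_{kl}^{\,mw_{kl}}$$
satisfies the first condition of Definition \ref{D:realizable}. For the second, we must show that $\tau_{0i}/t_i$ and $\tau_{12}/t_1t_2$ do not vanish identically on $\{t_1=\cdots=t_r=0\}$.

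Let the $i^{th}$ node join $y_i\in C_0$ to $p_i\in C_i$. We use the first variation of periods at a separating node \cite[Ch.~III]{Fay}, \cite{Ya}. It says that, along $t_i=0$ and for $k\neq i$,
$$\partial\tau_{ki}/\partial t_i=(\text{unit})\cdot\omega_k(y_i)\,\omega_i(p_i).$$
Taking $k=0$, and letting $y_i$ and $p_i$ move, proves the assertion for $\tau_{0i}$.

For $\tau_{12}$, take $k=1$ and $i=2$, and set $t_2=\cdots=t_r=0$. Then $\omega_1$ is a differential on a smoothing of $C_0\cup C_1$, and does not depend on the position of the other tails. Write the smoothing locally as $zz'=t_1$, with $z$ a coordinate on $C_1$ and $z'$ a coordinate on $C_0$. Since $\omega_1$ vanishes along $C_0=\{z=0\}$, we have
$$\omega_1=z\,h\,\frac{dz}{z}=-t_1\,h\,\frac{dz'}{z'^2},$$
where $h$ is holomorphic and $h(0,0)=\omega_1(p_1)$. For general $p_1$, the restriction of $\omega_1/t_1$ to $C_0$ has a double pole at $y_1$. It is therefore nonzero at a general point $y_2$, as required.
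\end{proof}

\section{Construction of the divisors}\label{S:global}
We now compare the local functions of Section \ref{S:local} with global sections of $D=a\lambda-\sum b_i\delta_i$.

\subsection{Orders of vanishing}\label{S:statement}
Complete $t_1,\ldots,t_r$ to a system of coordinates at $x$. For $\alpha\in\R^r_{>0}$ and a holomorphic germ $f=\sum_\nu f_\nu t^\nu$, with each $f_\nu$ a function of the remaining coordinates, set
$$v_\alpha(f)=\min\{\alpha\cdot\nu : f_\nu\neq0\}.$$
This extends to a valuation on meromorphic germs, and so gives a valuation of the function field of $\M_g$.

For $m$ sufficiently divisible, our trivialization of $\lambda$ turns a section $s\in H^0(\M_g,mD)$ into a meromorphic function $f_s$ on $X$ with $\divi f_s\geq m\sum b(S)B_S$.

\begin{definition}\label{D:mu}
Let $\ell(n)=\alpha\cdot n+c$ be an affine function on $\R^r$ with $\alpha\in\R^r_{>0}$. We set
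$$\mu_D(\ell)=c+\inf\left\{\tfrac1m\,v_\alpha(f_s)\ :\ 0\neq s\in H^0(\M_g,mD)\right\},$$
where $m$ runs over all sufficiently divisible positive integers.
\end{definition}

We will evaluate $\mu_D$ on a parabola of affine functions, and on one of its tangent lines. Put $c_{ij}(n)=n_i+n_j-b_2$, and define for $\sigma\in\R$
\begin{align*}
&\text{(I)}& q_\sigma&=\sigma^2c_{12}+(1-\sigma)^2c_{13}+c_{23},\\
&\text{(II)}& q_\sigma&=(2g_0-2)(\sigma^2n_1+n_2)+(1+\sigma)^2c_{12}.
\end{align*}
In either case, write
$$q_\sigma=A_0+\sigma A_1+\sigma^2A_2,\qquad \ell_\sigma=A_0+\sigma A_1 .$$
The linear part of $q_\sigma$ lies in $\R^r_{>0}$ for all $\sigma$, and that of $\ell_\sigma$ does for $0<\sigma<\frac12$. The linear part of $\ell_\sigma$ is independent of $D$, and its constant term is linear in $D$. Multiplying sections therefore gives
\begin{equation}\label{E:convex}
\mu_{eD+e'D'}(\ell_\sigma)\leq e\,\mu_D(\ell_\sigma)+e'\mu_{D'}(\ell_\sigma)\qquad\text{for } e,e'\in\Q_{>0},
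\end{equation}
where each $\ell_\sigma$ is formed using the coefficient $b_2$ of the divisor in question.

\begin{definition}
We say that $D$ is \emph{sharp} if $\mu_D(\ell_\sigma)\leq0$ for all $0<\sigma<\frac12$.
\end{definition}

In particular, a sharp divisor has an effective multiple. The following theorem contains the main result.

\begin{theorem}\label{T:main}
Suppose that $(b_i)$ satisfies \emph{(I)} or \emph{(II)}. Then there exists $a_0\in\Q$ such that $a_0\lambda-\sum b_i\delta_i$ is sharp. For any such $a_0$ and any rational $a>a_0$, the divisor $D=a\lambda-\sum b_i\delta_i$ is big and has no Zariski decomposition on any alteration of $\M_g$. The divisors so obtained include all rational classes in a nonempty open cone.
\end{theorem}

We deduce the theorem from two estimates, Propositions \ref{P:lower} and \ref{P:upper}, whose proofs occupy the rest of the section.

\begin{proof}
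The number $a_0$ exists by Proposition \ref{P:upper}(1), and $D$ is big because $\lambda$ is. Propositions \ref{P:lower} and \ref{P:upper}(2) give
\begin{equation}\label{E:two}
\mu_D(q_\sigma)\geq0\quad(\sigma\in\R),\qquad\qquad \mu_D(\ell_\sigma)<0\quad(0<\sigma<\tfrac12).
\end{equation}

Suppose that $D$ has a Zariski decomposition on some alteration. For a nonzero holomorphic germ $f$, the function $\alpha\mapsto v_\alpha(f)$ is a minimum of finitely many linear functions, by Dickson's lemma. Hence Proposition \ref{P:PL} applies, and the asymptotic order $v_\alpha(\|D\|)$ is piecewise linear in $\alpha$. It is also concave, being an infimum of concave functions. It is therefore a minimum of finitely many linear functions. The infimum in Definition \ref{D:mu} equals $v_\alpha(\|D\|)+\sum_i\alpha_ib(\{i\})$, so there is a finite set $\Pi\subset\R^r$ such that
$$\mu_D(\ell)=\min_{p\in\Pi}\ell(p)$$
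for every $\ell$ with positive linear part.

By the second inequality of \eqref{E:two}, a single point $p\in\Pi$ satisfies
$$A_0(p)+\sigma A_1(p)<0$$
for a sequence of positive $\sigma$ tending to zero. In particular, $A_0(p)\leq0$. By the first inequality, the polynomial $A_0(p)+\sigma A_1(p)+\sigma^2A_2(p)$ is nonnegative on $\R$. This forces $A_0(p)=0$ and then $A_1(p)=0$, a contradiction.

For the last assertion, choose a rational basis of the space of vectors $(b_i)$ whose members all satisfy (I), or all satisfy (II). Let $D_0,\ldots,D_{\lfloor g/2\rfloor}$ be sharp divisors with these boundary coefficients. Each of the two conditions defines a convex cone, and positive rational combinations of the $D_k$ are sharp by \eqref{E:convex}. The argument above therefore applies to every rational class in the interior of the cone spanned by $\lambda$ and the $D_k$.
\end{proof}

\subsection{The lower bound}\label{S:lower}
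This estimate needs no hypothesis on the coefficients of $D$.

\begin{proposition}\label{P:lower}
For every $D$ and every $\sigma\in\R$, we have $\mu_D(q_\sigma)\geq0$.
\end{proposition}
\begin{proof}
Let $0\neq s\in H^0(\M_g,mD)$. Call $\nu\in\Z^r$ a \emph{leading exponent} of $s$ if $v_\beta(f_s)=\beta\cdot\nu$ for some $\beta\in\R^r_{>0}$ whose entries are linearly independent over $\Q$. There are finitely many leading exponents, and such $\beta$ are dense. By continuity, for every $\alpha$ we have $v_\alpha(f_s)=\alpha\cdot\nu$ for some leading exponent $\nu$. It is thus enough to prove that $q_\sigma(n)\geq0$ when $n=\nu/m$ and $\nu$ is a leading exponent.

Let $W$ be the connected component of $B_1\cap\cdots\cap B_r$ containing $x$, and view $f_s$ as a holomorphic section of $\O_X(-m\sum b(S)B_S)$. Monomials in the ideals of $B_1,\ldots,B_r$, ordered by their $\beta$-weight, filter this sheaf near $W$. The graded pieces are line bundles on $W$. A section of one of them which vanishes near $x$ vanishes on all of $W$. It follows that the coefficient of $t^\nu$ in $f_s$ extends to a nonzero section of
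$$\O_W\Bigl(-\sum_{i=1}^r\nu_iB_i-m\sum_{S\neq\{1\},\ldots,\{r\}}b(S)B_S\Bigr).$$

Choose a point of $W$ near $x$ at which this section is nonzero. It corresponds to a smooth curve $C$ of genus $g_0$ with $r$ tails. Moving the points of attachment on $C$ does not change the Jacobian, and gives a map $C[r]\to W$. Pulling back the section, we see that
$$\sum_i\nu_i\psi_i-m\sum_{|I|\geq2}b(I)\,\delta_I$$
is an effective class on $C[r]$. In both (I) and (II), we have $b(I)=b_2$ whenever $|I|=2$. Push forward to $C^r$, use \eqref{E:psi}, and divide by $m$. We conclude that
$$L=\sum_i n_iK_i+\sum_{i<j}c_{ij}(n)\,\Delta_{ij}$$
has an effective multiple. By continuity, we may assume that $\sigma=d/e$ with $d,e\in\Z$ and $e>0$.
\begin{itemize}
\item[(I)] Here $C^3$ is an abelian variety, so $L$ is nef. Its degree on the curve $C\to C^3$, $y\mapsto([d]y,\,0,\,[e]y)$, is
$$d^2c_{12}(n)+(e-d)^2c_{13}(n)+e^2c_{23}(n)=e^2q_\sigma(n).$$
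\item[(II)] Let $H$ be the pullback of the principal polarization under the map $C^2\to J(C)$, $(y_1,y_2)\mapsto [e]y_1+[d]y_2$. This nef class has degree $g_0d^2$ on $\{\mathrm{pt}\}\times C$, degree $g_0e^2$ on $C\times\{\mathrm{pt}\}$, and degree $g_0(d+e)^2$ on $\Delta_{12}$. Hence $H\cdot L=g_0e^2q_\sigma(n)$.
\end{itemize}
In both cases, $q_\sigma(n)\geq0$.
\end{proof}

\subsection{The upper bound}\label{S:upper}
Fix $(b_i)$, and write $B=\sum b_i\delta_i$ and $D(a)=a\lambda-B$. We first explain how a local function bounds $\mu$.

\begin{lemma}[Globalization]\label{L:global}
Suppose that $(n_S)$ is realizable and that $n_S\geq b(S)$ for every cut $S$. Then there are arbitrarily large $a\in\Q$ such that
$$\mu_{D(a)}(\ell)\leq\ell(n_1,\ldots,n_r)$$
for every affine function $\ell$ with positive linear part.
\end{lemma}
\begin{proof}
Take $f$ and $m$ as in Definition \ref{D:realizable}. Replacing $f$ by a power of $\prod_{\gamma\in G}\gamma^*f$, we may assume that $f$ is $G$-invariant and that $mB$ is Cartier. We have $v_\alpha(f)=m\sum\alpha_in_i$ for all $\alpha$.

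Since $n_S\geq b(S)$, the function $f$ descends to a holomorphic section of $\O(-mB)$ on $\pi^{-1}(U/G)$. By GAGA for the proper morphism $\pi$, it defines a germ of the analytic sheaf associated to $\pi_*\O(-mB)$. This coherent sheaf becomes globally generated after twisting by any sufficiently high power of an ample line bundle on $A_g^*$. Thus, for $ma$ large and divisible, we can write
$$f=\sum_j h_jf_{s_j}$$
near $x$, where $s_j\in H^0(\M_g,mD(a))$ and the $h_j$ are holomorphic. It follows that $\min_jv_\alpha(f_{s_j})\leq v_\alpha(f)$ for every $\alpha$.
\end{proof}

\begin{proposition}\label{P:upper}
Suppose that $(b_i)$ satisfies \emph{(I)} or \emph{(II)}.
\begin{itemize}
\item[(1)] The divisor $D(a_0)$ is sharp for some $a_0\in\Q$.
\item[(2)] If $D(a_0)$ is sharp and $a>a_0$ is rational, then $\mu_{D(a)}(\ell_\sigma)<0$ for all $0<\sigma<\frac12$.
\end{itemize}
\end{proposition}
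\begin{proof}
For a weighting $w$, write $n(w)=(n_1(w),\ldots,n_r(w))$. All the weightings below satisfy $n_{\{i,j\}}(w)=b_2$ for $1\leq i<j\leq r$. Since $n_i+n_j-n_{\{i,j\}}=2w_{ij}$, this gives
\begin{equation}\label{E:c}
c_{ij}(n(w))=2w_{ij}.
\end{equation}
The proof has three steps. We find a weighting at which $A_0$ and $A_1$ both vanish, we perturb it to make $\ell_\sigma$ negative, and we interpolate between the two.

\begin{Step1}
Construction of a sharp divisor.
\end{Step1}
In case (I), choose a rational number $e$ with
$$b_3<e<\min\{b_2/2,\ b_2-b_1\},$$
and put $p=b_2/2-e$. Both $e$ and $p$ are positive. Define $w^0$ by
$$w_{01}=w_{02}=b_2/2,\qquad w_{03}=e,\qquad w_{12}=p,\qquad w_{13}=w_{23}=0 .$$
The three cuts with $|S|=2$ have $n_S=b_2=b(S)$. The other four satisfy the strict inequalities
\begin{equation}\label{E:strict}
n_0=b_2+e>b_1,\qquad n_1=n_2=b_2-e>b_1,\qquad n_3=e>b_3 .
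\end{equation}

In case (II), define $w^0$ by $w_{01}=b_2$ and $w_{02}=w_{12}=0$. Then $n_0=n_1=b_2$ and $n_2=0$, so again $n_S\geq b(S)$ for every cut.

In both cases, \eqref{E:c} shows that $q_\sigma(n(w^0))$ is a constant multiple of $\sigma^2$. Hence $\ell_\sigma(n(w^0))=0$ for all $\sigma$. Proposition \ref{P:realizable}(2) and Lemma \ref{L:global} now give (1).

\begin{Step2}
For each $0<\sigma<\frac12$, there is an admissible weighting $w$ such that $n_S(w)\geq b(S)$ for all $S$ and $\ell_\sigma(n(w))<0$.
\end{Step2}
Let $\epsilon$ be a small positive rational number. In case (I), set
$$w_{12}=p(1-\epsilon),\qquad w_{13}=p\epsilon,\qquad w_{23}=-p\epsilon(1-\epsilon),$$
and set $w_{0k}=b_2/2-w_{ij}$ whenever $\{i,j,k\}=\{1,2,3\}$. The cuts with $|S|=2$ still have $n_S=b_2$. Since $w\to w^0$ as $\epsilon\to0$, the other cuts satisfy $n_S>b(S)$ by \eqref{E:strict}. The only negative entry of $w$ is $w_{23}$, and we check the four forms of Definition \ref{D:weighting} in turn.
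\begin{itemize}
\item $Q_0=p\,(u_1-(1-\epsilon)u_2-\epsilon u_3)^2$ is semidefinite.
\item $Q_1$ is a form in the two variables $u_0-u_2$ and $u_0-u_3$. It is positive definite in these variables at $\epsilon=0$, and hence for small $\epsilon$.
\item $Q_2$ does not involve $w_{23}$, because $g_2=1$.
\item $Q_3$ does not involve $w_{23}$ if $g=4$. If $g>4$, it is positive definite at $\epsilon=0$, and hence for small $\epsilon$.
\end{itemize}
Thus $w$ is admissible. By \eqref{E:c}, we have $q_\sigma(n(w))=2Q_0(\sigma,0,1)=2p(\sigma-\epsilon)^2$ identically in $\sigma$. Therefore
$$\ell_\sigma(n(w))=2p\,\epsilon\,(\epsilon-2\sigma),$$
which is negative for $\epsilon<2\sigma$.

In case (II), first choose a rational number $\kappa$ with
$$\frac{g_0-1}{g_0+2\sigma}<\kappa<\frac{g_0-1}{g_0}.$$
This is possible because $g_0=g-2\geq2$. Set
$$w_{01}=b_2-\epsilon,\qquad w_{02}=\epsilon,\qquad w_{12}=-\kappa\epsilon .$$
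For small $\epsilon$, we have $n_0=b_2$, $n_1=b_2-(1+\kappa)\epsilon>0$ and $n_2=(1-\kappa)\epsilon>0$. Hence $n_S\geq b(S)$ for all $S$. The forms $Q_1$ and $Q_2$ do not involve $w_{12}$, because $g_1=g_2=1$. The remaining form is
$$Q_0=\frac{g_0-1}{g_0}\bigl((b_2-\epsilon)u_1^2+\epsilon u_2^2\bigr)-\kappa\epsilon(u_1-u_2)^2 .$$
Its $u_1^2$-coefficient is positive, and its determinant is
$$\frac{g_0-1}{g_0}\,b_2\Bigl(\frac{g_0-1}{g_0}-\kappa\Bigr)\epsilon+O(\epsilon^2)>0 .$$
Thus $w$ is admissible. Finally,
$$\ell_\sigma(n(w))=(2g_0-2)n_2+(1+2\sigma)c_{12}=2\epsilon\bigl(g_0-1-(g_0+2\sigma)\kappa\bigr)<0 .$$

\begin{Step3}
Interpolation.
\end{Step3}
Fix $a>a_0$ and $\sigma$, and take $w$ as in Step 2. For small rational $\eta>0$, the function $\ell_\sigma$ is still negative at $n(w)+(\eta,\ldots,\eta)$. By Proposition \ref{P:realizable}(1) and Lemma \ref{L:global}, there is a rational number $a'>a$, depending on $\sigma$, with $\mu_{D(a')}(\ell_\sigma)<0$. Write $a=(1-\xi)a_0+\xi a'$ with $0<\xi<1$. Then \eqref{E:convex} gives
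$$\mu_{D(a)}(\ell_\sigma)\leq(1-\xi)\,\mu_{D(a_0)}(\ell_\sigma)+\xi\,\mu_{D(a')}(\ell_\sigma)<0 .$$
This proves (2).
\end{proof}

\appendix
\section{Zariski decompositions and piecewise linearity}\label{A:PL}
Let $D$ be a big $\Q$-Cartier divisor on a normal projective variety $V$. Let $v$ be a real valuation of $\C(V)$ which is trivial on $\C$. We evaluate $v$ on a Cartier divisor using a local equation at the center of $v$, and extend by linearity. The \emph{asymptotic order} of $D$ is
$$v(\|D\|)=\inf\{v(D')\ :\ 0\leq D'\sim_\Q D\}.$$
We call a function on $\R^r_{>0}$ \emph{piecewise linear} if it is linear on each cone of a finite polyhedral subdivision. For birational morphisms, the following criterion is essentially the one behind Nakayama's example. We include a proof which covers alterations.

\begin{proposition}\label{P:PL}
Let $v_\alpha$, $\alpha\in\R^r_{>0}$, be real valuations of $\C(V)$, trivial on $\C$, such that $\alpha\mapsto v_\alpha(h)$ is piecewise linear for every $h\in\C(V)^*$. If $D$ has a Zariski decomposition on some alteration of $V$, then $\alpha\mapsto v_\alpha(\|D\|)$ is piecewise linear.
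\end{proposition}

Fix such a decomposition $\phi^*D=P+N$ on $Y$. We first show that $N$ computes all asymptotic orders.

\begin{lemma}\label{L:order}
If $\tilde v$ is any extension of $v$ to $\C(Y)$, then $v(\|D\|)=\tilde v(N)$.
\end{lemma}
\begin{proof}
We claim that $v(\|D\|)=\tilde v(\|\phi^*D\|)$. Pulling back divisors gives the inequality $\geq$. Conversely, let $mD$ be Cartier, with local equation $d$ at the center of $v$, and let $h\in H^0(Y,m\phi^*D)\subset\C(Y)$ be nonzero. Since $V$ is normal and $\phi$ is proper, the $i^{th}$ coefficient $e_i$ of the characteristic polynomial of $h$ over $\C(V)$ lies in $H^0(V,imD)$. Hence
$$\tilde v(hd)\geq\min_{i\geq1}\tfrac1i\,v(e_id^i)\geq m\,v(\|D\|),$$
which proves the claim.

By the definition of a Zariski decomposition, every effective divisor $D'\sim_\Q\phi^*D$ satisfies $D'\geq N$. Thus $\tilde v(\|\phi^*D\|)\geq\tilde v(N)$. The definition also shows that $P$ is big, so there is an effective $\R$-divisor $E$ with $P-E$ ample. Since $P$ is nef, $P-\epsilon E$ is ample for $0<\epsilon\leq1$. Rounding the coefficients of $N+\epsilon E$ up slightly, we obtain effective $\Q$-divisors $N_\epsilon\to N$, with fixed support, such that $\phi^*D-N_\epsilon$ is ample. A multiple of this ample divisor has a member which does not contain the center of $\tilde v$. Hence $\tilde v(\|\phi^*D\|)\leq\tilde v(N_\epsilon)$, and we let $\epsilon\to0$.
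\end{proof}

\begin{proof}[Proof of Proposition \ref{P:PL}]
Let $K$ be a Galois closure of $\C(Y)/\C(V)$, with group $\Gamma$. For each $\alpha$, choose an extension $\tilde v_\alpha$ of $v_\alpha$ to $K$. By Lemma \ref{L:order},
$$|\Gamma|\cdot v_\alpha(\|D\|)=\sum_{\gamma\in\Gamma}(\tilde v_\alpha\circ\gamma)(N).$$
The divisor $N$ is a real linear combination of very ample divisors. It is therefore enough to show that the right side is piecewise linear when $N$ is replaced by a very ample divisor $H$.

Let $h_0,\ldots,h_s\in\C(Y)$ be a basis of $H^0(Y,H)$. Since $H$ is basepoint-free, every valuation $u$ satisfies $u(H)=-\min_iu(h_i)$. By Gauss's lemma, $\sum_\gamma\min_i\tilde v_\alpha(\gamma h_i)$ is the minimum of $v_\alpha$ on the nonzero coefficients of the polynomial
$$\prod_{\gamma\in\Gamma}\bigl(\gamma(h_0)T_0+\cdots+\gamma(h_s)T_s\bigr)\ \in\ \C(V)[T_0,\ldots,T_s].$$
This polynomial does not depend on $\alpha$, so the minimum is piecewise linear.
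\end{proof}

\begin{thebibliography}{ELMNP}
\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba, P. Griffiths, \emph{Geometry of Algebraic Curves, Volume II}, Springer, 2011.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BBHJ]{BBHJ} A. Botero, J. I. Burgos Gil, D. Holmes, R. de Jong, \emph{Rings of Siegel--Jacobi forms of bounded relative index are not finitely generated}, Duke Math. J. 173 (2024).
\bibitem[Br]{Br} L. Braun, \emph{The moduli space of stable rational curves with seven marked points is not a Mori Dream Space}, arXiv:2611.41144.
\bibitem[CLV]{CLV} S. Cacciola, A. F. Lopez, F. Viviani, \emph{Moriwaki divisors and the augmented base loci of divisors on the moduli space of curves}, arXiv:1305.1265.
\bibitem[CT]{CT} A.-M. Castravet, J. Tevelev, \emph{$\M_{0,n}$ is not a Mori dream space}, Duke Math. J. 164 (2015).
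\bibitem[CC]{CC} D. Chen, I. Coskun, \emph{Extremal effective divisors on $\M_{1,n}$}, Math. Ann. 359 (2014).
\bibitem[CH]{CH} M. Cornalba, J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. 53 (1986).
\bibitem[ELMNP]{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, M. Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier 56 (2006).
\bibitem[Fay]{Fay} J. Fay, \emph{Theta Functions on Riemann Surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem[Ke]{Ke} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).
\bibitem[Mu]{Mu} S. Mullane, \emph{Non-polyhedral effective cones from the moduli space of pointed curves}, Trans. Amer. Math. Soc. 374 (2021).
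\bibitem[Nak]{Nak} N. Nakayama, \emph{Zariski-decomposition and Abundance}, MSJ Memoirs 14, 2004.
\bibitem[Nam]{Nam} Y. Namikawa, \emph{On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform}, Nagoya Math. J. 52 (1973).
\bibitem[Ra]{Ra} A. Rabindranath, \emph{Some surfaces with non-polyhedral nef cones}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem[Vo]{Vo} P. Vojta, \emph{Mordell's conjecture over function fields}, Invent. Math. 98 (1989).
\bibitem[Ya]{Ya} A. Yamada, \emph{Precise variational formulas for abelian differentials}, Kodai Math. J. 3 (1980).
\bibitem[Za]{Za} O. Zariski, \emph{The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. 76 (1962).
\end{thebibliography}
\end{document}
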